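\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{thmfano}{Theorem \ref{thm:fano}}
\newtheorem*{thmnef}{Theorem \ref{thm:nef}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{On backward convergence of the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete Calabi-Yau metric on the complement of an
anticanonical divisor is the limit, as $t\to-\infty$, of an ancient
K\"ahler-Ricci flow on the compact manifold, provided that its potential
grows like a power of the logarithm of the defining section. The divisor
may be singular and no symmetry is assumed. We then apply this on Fano
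manifolds, and on some manifolds whose anticanonical bundle is only
semipositive.
\end{abstract}

\maketitle

\section{Introduction}
On a compact K\"ahler manifold $X$ of dimension $n$ we consider the
K\"ahler-Ricci flow
\begin{equation}\label{eq:KRF}
\frac{\partial}{\partial t}\omega(t)=-\mathrm{Ric}(\omega(t)).
\end{equation}
When $X$ is Fano, Munteanu and Sz\'ekelyhidi~\cite{MS} gave criteria for
the normalized flow in the class $2\pi c_1(X)$ to converge to a
K\"ahler-Einstein metric. The forward limit is now understood on every
Fano manifold, see \cite{Bam}, \cite{CW}, \cite{CSW}. This theory rests on
Perelman's estimates \cite{ST}, whose constants depend on the initial
metric. To see what can happen when these constants degenerate, one is
led to \emph{ancient} solutions, that is, solutions defined for all
$t<0$.

\begin{question}\label{q}
Which compact K\"ahler manifolds carry ancient K\"ahler-Ricci flows, and
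what are the limits of these flows as $t\to-\infty$?
\end{question}

On $\mathbf{P}^1$ the answer is due to Daskalopoulos, Hamilton and
Sesum~\cite{DHS}. Besides the shrinking sphere there is only the solution
of King~\cite{King} and Rosenau~\cite{Ros}, which comes out of a flat
cylinder. In higher dimensions, collapsed ancient Ricci flows on compact
manifolds have been found with the help of symmetry, see \cite{Fat},
\cite{BKN}, \cite{LW}, and ancient flows coming out of orbifolds have been
found by gluing \cite{BK}, \cite{DO}. Takahashi~\cite{Tak} constructed a
noncompact ancient flow coming out of the Euclidean Schwarzschild metric.

The flat cylinder is a complete Calabi-Yau metric on the complement of an
anticanonical divisor of $\mathbf{P}^1$. Our main result extends the
King-Rosenau solution to all dimensions from this point of view. Let
$\sigma$ be a holomorphic section of $K_X^{-1}$ with zero divisor
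$D\neq\emptyset$, and let $U=X\setminus D$. Suppose that $K_X^{-1}$ has a
smooth metric with curvature $\theta\geqslant0$, and let $\alpha\geqslant
0$ be a smooth closed $(1,1)$-form with $\alpha+\theta>0$. On a Fano
manifold we can take $\alpha=0$. We write
\[ x=-\log|\sigma|^2,\qquad
\Omega=i^{n^2}\sigma^{-1}\wedge\overline{\sigma^{-1}},\]
and we scale the metric on $K_X^{-1}$ so that $x\geqslant3$.

\begin{mainthm}
Let $\omega=\alpha+\ddb\Psi$ be a complete K\"ahler metric on $U$ with
$\omega^n=\Omega$. Suppose that
\begin{equation}\label{eq:hyp}
\alpha\leqslant A\omega,\qquad A^{-1}x^p\leqslant\Psi\leqslant Ax^p
\end{equation}
for some $A\geqslant 1$ and $p>1$. Then there is a smooth solution
$\omega(t)\in[\alpha-t\theta]$ of \eqref{eq:KRF} on $X\times(-\infty,0)$
which converges to $\omega$ in $C^\infty_{loc}(U)$ as $t\to-\infty$,
faster than any power of $|t|$.
\end{mainthm}

\noindent The convergence involves neither rescaling nor diffeomorphisms.
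The flows are collapsed, and they are of Type II whenever $\omega$ is not
flat (Corollary~\ref{cor:collapsed}).

We prove the theorem in Section~\ref{sec:main}. A gluing construction
would need a model for the region where the flow closes up along $D$, and
near a singular point of $D$ it is not clear what that model should be.
The new ingredient is the barrier in Lemma~\ref{lem:barrier}, which needs
no such model. The boundary of the region where the flow is nearly static
recedes, backward in time, much faster than heat diffuses. This leaves
room for an error in the volume form by any power of $|t|$ outside that
region. A crude cap, obtained from Ko\l odziej's estimate, is then good
enough.

In Section~\ref{sec:fano} we apply this to the metrics of
Tian-Yau~\cite{TY} and Collins-Li~\cite{CL}.
\begin{thmfano}
Let $X$ be a Fano manifold with $n\geqslant2$ and let $D\in|-K_X|$.
Suppose that either $D$ is smooth, or $n\geqslant3$ and $D$ is the sum of
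two smooth transverse divisors which are linearly equivalent to positive
multiples of one ample divisor. Then $X$ carries a collapsed ancient
K\"ahler-Ricci flow $\omega(t)\in2\pi|t|c_1(X)$ such that
$|t|^{-1}\omega(t)\to2\pi[D]$ as $t\to-\infty$.
\end{thmfano}
\noindent Already on $\mathbf{P}^2$ this gives a continuous family of
ancient flows with finite automorphism groups. An elliptic counterpart is
the theorem of Biquard and Guenancia~\cite{BG}, who obtain the Tian-Yau
metric as a rescaled limit of conical K\"ahler-Einstein metrics.

In Section~\ref{sec:nef} we treat manifolds which need not be Fano.
\begin{thmnef}
Each of the following metrics is the backward limit of an ancient
K\"ahler-Ricci flow on $X$.
\begin{enumerate}
\item The asymptotically cylindrical Calabi-Yau metrics of \cite{HHN} on
$X\setminus D$, where $X\to\mathbf{P}^1$ is a fibration and $D\in|-K_X|$ is
a smooth fibre.
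\item Any invariant flat K\"ahler metric on the open orbit
$(\mathbf{C}^*)^n$ of a projective toric manifold $X$ with $-K_X$ nef.
\end{enumerate}
\end{thmnef}
\noindent The second case is analogous to the ancient mean curvature
flows of Bourni, Langford and Tinaglia~\cite{BLT}.

These results fall short of a full answer to Question~\ref{q}. We do not
show that every Fano manifold carries an ancient flow. Also, our flow is
singled out by a maximality property, but we do not prove that it is the
only one with the given backward limit.

\section{Background}
It is convenient to use the backward time $s=-t$. Let
$dV=e^{-x}\Omega$. This is a smooth volume form on $X$ with Ricci form
$\theta$, and $\ddb x=\theta$ on $U$. The forms $\alpha+s\theta$ are
K\"ahler for $s>0$. The metrics $\omega_s=\alpha+s\theta+\ddb\phi_s$
solve \eqref{eq:KRF} if
\begin{equation}\label{eq:phi}
\frac{\partial\phi}{\partial s}
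+\log\frac{(\alpha+s\theta+\ddb\phi)^n}{dV}=0 .
\end{equation}
On $U$ we also use the potential $\psi=\phi+sx$. In terms of it the left
side of \eqref{eq:phi} is
\[ \cL(\psi)=\frac{\partial\psi}{\partial s}
+\log\frac{(\alpha+\ddb\psi)^n}{\Omega}.\]
In particular $\cL(\psi)$ extends smoothly across $D$ whenever $\psi-sx$
extends to a smooth K\"ahler potential. Note that $\cL(\Psi)=0$.

We will use the following known results.
\begin{itemize}
\item[(a)] (\cite{TZ}, \cite{SoT}, \cite{GZ}.) Given a smooth K\"ahler
potential at $s=S$, Equation \eqref{eq:phi} has a smooth solution for
$s\in(0,S]$. On compact subsets of $X\times(0,S)$ each of its $C^k$ norms
is bounded in terms of the background data and $\sup_X|\phi_S|$.
\item[(b)] (\cite{Yau}, \cite{Kol}.) Let $\beta$ be a K\"ahler form and
let $f>0$ be smooth with $\int_Xf\,dV=\int_X\beta^n$. Then there is a
smooth K\"ahler potential $\rho$ with $(\beta+\ddb\rho)^n=f\,dV$ and
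$\sup_X\rho=0$. Moreover $\sup_X|\rho|$ is bounded in terms of the
background data and $\int_Xf(1+\log^+f)^{n+1}dV$.
\item[(c)] (\cite{Wang}, following \cite{Sav}.) Let $H(M,z)$ be continuous
and nondecreasing in the symmetric matrix $M$, with $H(0,z)=0$. Suppose
that $H$ is smooth and uniformly elliptic near $M=0$. If
$\partial_tw=H(D^2w,z)$ on a parabolic cylinder and $\sup|w|$ is
sufficiently small, then the $C^{2,1/2}$ norm of $w$ on a smaller cylinder
is as small as we wish.
\end{itemize}

\section{The main argument}\label{sec:main}
Throughout this section $q=p/(p-1)$. We prove the following more precise
statement.

\begin{theorem}\label{thm:main}
Let $\omega=\alpha+\ddb\Psi$ be a complete K\"ahler metric on $U$ which
satisfies $\omega^n=\Omega$ and \eqref{eq:hyp}. Among the smooth solutions
of \eqref{eq:phi} on $X\times(0,\infty)$ with $\psi\leqslant\Psi$ there is
a largest one. As $s\to\infty$ it has the following properties.
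\begin{enumerate}
\item For every $m_0<q$ and every $j$, we have $\Psi-\psi_s=O(s^{-j})$
uniformly on the set $\{\Psi\leqslant s^{m_0}\}$.
\item For every $j$, we have $\omega_s-\omega=O(s^{-j})$ in each $C^k$
norm on each compact subset of $U$.
\item $C^{-1}s^q\leqslant\mathrm{osc}_X\,\phi_s\leqslant Cs^q$ for some
constant $C$.
\end{enumerate}
\end{theorem}

The proof requires three lemmas.

\begin{lemma}\label{lem:gradient}
After increasing $A$, we have
$i\partial\Psi\wedge\bar\partial\Psi\leqslant A\Psi\,\omega$.
\end{lemma}
\begin{proof}
We have $\mathrm{tr}_\omega\ddb\Psi=n-\mathrm{tr}_\omega\alpha$. So the
Riemannian Laplacian of $\omega$ satisfies $|\Delta\Psi|\leqslant B$ for
some constant $B$. Let $P_t$ be the heat semigroup of $\omega$. Since
$\omega$ is complete and Ricci flat,
\[ |P_t\Delta\Psi|\leqslant B,\qquad
|\nabla P_t\Delta\Psi|\leqslant Bt^{-1/2}.\]
Fix $z\in U$ and put $r^2=\Psi(z)$. For $0\leqslant t\leqslant r^2$ the
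function
\[ h=\Psi+Br^2+\int_0^tP_{t'}\Delta\Psi\,dt' \]
is a positive solution of the heat equation with
$|\partial_th|\leqslant B$. At $(z,r^2)$ we have $h\leqslant(1+2B)r^2$, so
the Li-Yau inequality \cite{LY} gives
\[ |\nabla h|^2\leqslant h\,\partial_th+\frac{n}{r^2}h^2\leqslant Cr^2 .\]
Hence $|\nabla\Psi|(z)\leqslant|\nabla h|(z,r^2)+2Br\leqslant C'r$.
\end{proof}

The next lemma provides the cap. Put $K=np+2$, and for
$0<\tau\leqslant e^{-3}$ let
\[ x_\tau=-\log(|\sigma|^2+\tau). \]
This is a smooth function on $X$ with $2\leqslant x_\tau\leqslant x$ and
\begin{equation}\label{eq:xtau}
x_\tau\geqslant\min(x,-\log\tau)-1 .
\end{equation}

\begin{lemma}\label{lem:cap}
For $R\geqslant1$ we have
\begin{equation}\label{eq:volume}
\int_{\{x<R\}}\Omega\leqslant CR^{n(p-1)} .
\end{equation}
Moreover there are smooth K\"ahler potentials $\rho_\tau$ for
$\alpha+\theta$ such that
\[ -C\leqslant\rho_\tau\leqslant0,\qquad
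(\alpha+\theta+\ddb\rho_\tau)^n\geqslant C^{-1}e^{x_\tau}x_\tau^{-K}\,dV,\]
with $C$ independent of $\tau$.
\end{lemma}
\begin{proof}
Let $a=2^{p+1}AR^{p-1}$. Then $a(x-R)>\Psi$ near $\{x=2R\}$, while
$a(x-R)<\Psi$ on $\{x\leqslant R\}$. Let $w$ be a regularized maximum of
$\Psi$ and $a(x-R)$ on $\{x\leqslant2R\}$, extended by $a(x-R)$ to the rest
of $U$. The function $w-ax$ is constant near $D$. So
$\alpha+a\theta+\ddb(w-ax)$ is a smooth semipositive form on $X$, and it
equals $\omega$ on $\{x<R\}$. Therefore
\[ \int_{\{x<R\}}\Omega\leqslant\int_X(\alpha+a\theta)^n,\]
which gives \eqref{eq:volume}.

Let $f_\tau=e^{x_\tau}x_\tau^{-K}$. These functions have a uniform positive
lower bound, and $\log f_\tau\leqslant x_\tau$. The function
$e^yy^{n+1-K}$ is increasing for $y\geqslant K$, so
\[ \int_Xf_\tau(1+\log^+f_\tau)^{n+1}dV
\leqslant C+C\int_Ux^{n+1-K}\,\Omega. \]
Since $K-n-1=n(p-1)+1$, the last integral is finite by \eqref{eq:volume}.
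In particular $\int_Xf_\tau\,dV$ is uniformly bounded above and away from
zero. We now apply (b) to the appropriate constant multiple of $f_\tau$.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $m_0<q$ and $j>0$. There are constants $s_0$ and $C$ with the following
property. For each $T>s_0$ there is a function $u$ on $U\times[s_0,T]$
such that
\begin{enumerate}
\item $u-sx$ extends continuously to $X\times[s_0,T]$, and it is
$(\alpha+s\theta)$-plurisubharmonic for each $s$;
\item $sx-Cs^q\leqslant u\leqslant\Psi$ everywhere, and
$u\geqslant\Psi-Cs^{-j}$ on $\{\Psi\leqslant s^{m_0}\}$;
\item if $\phi$ is a smooth solution of \eqref{eq:phi} on
$X\times[s_0,T]$ with $\psi_T\geqslant u_T$, then $\psi_s\geqslant u_s$
for all $s\in[s_0,T]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $m$ with $\max(1,m_0)<m<q$, and then integers $N$ and $k$ with
\begin{equation}\label{eq:choice}
N\geqslant j+q+1,\qquad k(m-1)\geqslant N,\qquad k(m-m_0)\geqslant N .
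\end{equation}
We set
\[ M=s^m,\qquad \xi=\frac{\Psi}{M},\qquad \epsilon=s^{-N},\qquad
\delta=\frac{m-1}{2}.\]
A dot denotes the derivative in $s$. The constants $c,C>0$ below may depend
on these choices, but not on $s$, $T$ or $\tau$. The same holds for
$s_0\geqslant2$, which we increase finitely many times.

\smallskip\noindent\emph{The inner piece.} Let $\gamma=1/(2A)$, and define
$\chi$ on $[0,\infty)$ by
\[ \chi(0)=0,\qquad\chi'(\xi)=(1+\xi^k)^{-\gamma/k}.\]
Then $\xi-\xi^{k+1}\leqslant\chi(\xi)\leqslant\xi$. We also have
$\chi(\xi)\geqslant\xi/2$ for $\xi\leqslant1$, and $\chi(\xi)/\xi\to0$ as
$\xi\to\infty$. Fix $L>2$ such that
\begin{equation}\label{eq:L}
\chi(\xi)<\frac{\xi}{8A^2}\qquad\text{for }\xi\geqslant L/2 .
\end{equation}
Let $F=M\chi(\xi)$. Since $0<\chi'\leqslant1$ and $\chi''\leqslant0$,
Lemma~\ref{lem:gradient} gives
\begin{equation}\label{eq:F1}
\begin{aligned}
\alpha+\ddb F&=\chi'\omega+(1-\chi')\alpha
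+M^{-1}\chi''\,i\partial\Psi\wedge\bar\partial\Psi\\
&\geqslant(\chi'+A\xi\chi'')\,\omega\\
&=\chi'\left(1-\frac{\xi^k}{2(1+\xi^k)}\right)\omega
\;\geqslant\; e^{-2\xi^k}\omega .
\end{aligned}
\end{equation}
On $[0,L]$ we have $(\chi-\xi\chi')'=-\xi\chi''\geqslant c\,\xi^k$, and so
\begin{equation}\label{eq:F2}
\dot F=\dot M(\chi-\xi\chi')\geqslant c\,s^{m-1}\xi^{k+1}
\qquad\text{where }\xi\leqslant L .
\end{equation}

\smallskip\noindent\emph{The outer piece.} Define functions $a,\kappa,y,B$
of $s$ by
\[ (1-\epsilon)a+\epsilon=s,\qquad\kappa=\frac{2-s^{-\delta}}{8A},\qquad
p\kappa y^{p-1}=a,\qquad B=\frac{(p\kappa)^{1-q}}{q}. \]
For $s\geqslant s_0$ the function $a$ is increasing and
$s\leqslant a\leqslant2s$. Moreover $B$ is bounded and $y^p$ is comparable
to $s^q$. Let
\[ G=\max_{0\leqslant b\leqslant a}(bx-Bb^q)=
\begin{cases}\kappa x^p&\text{if }x\leqslant y,\\
\kappa y^p+a(x-y)&\text{if }x\geqslant y.\end{cases} \]
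This function is plurisubharmonic on $U$, because $\theta\geqslant0$.
Taking $b=1$ and $b=a$, and using $\kappa\leqslant1/(4A)$, we get
\begin{equation}\label{eq:G}
\max(x-C,\;ax-Cs^q)\leqslant G\leqslant\Psi/4 .
\end{equation}

\smallskip\noindent\emph{Definition of $u$.} Where $\xi\leqslant1$ we have
$F\geqslant\Psi/2>G$. Where $\xi\leqslant L$ we have
$x^p\leqslant ALs^m<y^p$ for $s\geqslant s_0$, because $m<q$. At such
points $G=\kappa x^p\geqslant\Psi/(8A^2)$. By \eqref{eq:L} it follows that
$G>F$ where $L/2\leqslant\xi\leqslant L$. Therefore
\[ v=\begin{cases}\max(F,G)&\text{if }\xi<L,\\
G&\text{if }\xi\geqslant L\end{cases}\]
is continuous and $\alpha$-plurisubharmonic, and
$G\leqslant v\leqslant\Psi$. Choose $\tau$ so small that
$-\log\tau\geqslant y$ for all $s\in[s_0,T]$. We define
\[ u=(1-\epsilon)v+\epsilon(x+\rho_\tau)-C_1s^{1-N}, \]
where the large constant $C_1$ will be fixed below.

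Near $D$ we have $v=ax-Ba^q$. By the definition of $a$, the function
$u-sx$ then extends smoothly across $D$, and (1) follows. Since
$x\leqslant\Psi+C$, we have $u\leqslant\Psi$ once $C_1$ is large. The bound
$u\geqslant sx-Cs^q$ follows from \eqref{eq:G}. On
$\{\Psi\leqslant s^{m_0}\}$ we have $v=F\geqslant\Psi(1-\xi^k)$, and
$\xi^k\leqslant s^{-N}$ by \eqref{eq:choice}. So on this set
\[ \Psi-u\leqslant2s^{m_0-N}+Cs^{1-N}\leqslant Cs^{-j}. \]
This proves (2).

\smallskip\noindent\emph{The differential inequality.} Fix a point
$(z,s)\in X\times[s_0,T)$. We will find a function $\tilde u$ near this
point with the following properties. The function $\tilde u-sx$ is a
smooth K\"ahler potential, $\tilde u\leqslant u$ at all times
$s'\geqslant s$, and at $(z,s)$ we have
\begin{equation}\label{eq:sub}
\tilde u=u,\qquad\cL(\tilde u)>0 .
\end{equation}
At points of $D$ we compare $\tilde u$ and $u$ after subtracting $sx$. In
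each case $\tilde u$ is given by the formula for $u$, with $v$ replaced by
a smooth function $\tilde v$ which touches $v$ from below. Thus
\begin{equation}\label{eq:dot}
\dot{\tilde u}=(1-\epsilon)\dot{\tilde v}
+|\dot\epsilon|(\tilde v-x-\rho_\tau)+(N-1)C_1s^{-N}.
\end{equation}

Suppose first that $\xi<L$ and $F\geqslant G$ at $(z,s)$. We take
$\tilde v=F$. At our point $F-x\geqslant-C$ by \eqref{eq:G}, and
$\alpha+\ddb\tilde u\geqslant(1-\epsilon)e^{-2\xi^k}\omega$ by
\eqref{eq:F1}. Using \eqref{eq:F2} and \eqref{eq:dot} we obtain
\[ \cL(\tilde u)\geqslant c\,s^{m-1}\xi^{k+1}-2n\xi^k-Cs^{-N}
+(N-1)C_1s^{-N}. \]
The sum of the first two terms can be negative only if
$\xi\leqslant Cs^{1-m}$. In that case it is at least
$-Cs^{-k(m-1)}\geqslant-Cs^{-N}$. So \eqref{eq:sub} holds if $C_1$ is
large enough, and we now fix $C_1$.

At every other point we have $v=G$, and either $\xi>1$ or $z\in D$. In
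particular
\begin{equation}\label{eq:far}
\dot\kappa\,\min(x,y)^p\geqslant c\,s^{-1-\delta}s^m=c\,s^\delta .
\end{equation}
If $x(z)\leqslant y$, we take $\tilde v=bx-Bb^q$, where $b$ is the constant
given by the value of $p\kappa x^{p-1}$ at $(z,s)$. Since $a$ is
increasing, $\tilde v\leqslant G$ at all times $s'\geqslant s$. From
$\dot B=-(p\kappa)^{-q}\dot\kappa$ we get $\dot{\tilde v}=\dot\kappa x^p$
at our point. If $x(z)>y$ or $z\in D$, we take
$\tilde v=\kappa y^p+a(x-y)$. Then
\[ \dot{\tilde v}=\dot\kappa y^p+\dot a(x-y),\qquad
\tilde v-x=(\kappa y^p-y)+(a-1)(x-y). \]
Here $\kappa y^p-y\geqslant-C$, and the total coefficient of $x-y$ in
\eqref{eq:dot} is
\[ (1-\epsilon)\dot a-\dot\epsilon(a-1)
=\frac{d}{ds}\big((1-\epsilon)a+\epsilon\big)=1 .\]
In both cases \eqref{eq:dot} and \eqref{eq:far} give
\[ \dot{\tilde u}\geqslant\max(x-y,0)+c\,s^\delta-C .\]
If $z\in D$, this inequality and the next one hold at all nearby points of
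$U$.

In both cases $\alpha+\ddb\tilde v\geqslant0$, so
$\alpha+\ddb\tilde u\geqslant\epsilon(\alpha+\theta+\ddb\rho_\tau)$. By
Lemma~\ref{lem:cap},
\[ \log\frac{(\alpha+\ddb\tilde u)^n}{\Omega}\geqslant
x_\tau-x-K\log x_\tau-C\log s .\]
Adding the last two inequalities, we get
\begin{equation}\label{eq:outer}
\cL(\tilde u)\geqslant c\,s^\delta-C\log s
+\big[x_\tau-K\log x_\tau-\min(x,y)\big].
\end{equation}
By continuity this holds on $D$ as well.

We claim that the bracket in \eqref{eq:outer} is at least $-1-K\log(y+K)$.
If $x_\tau\leqslant y+K$, this follows from \eqref{eq:xtau} and the choice
of $\tau$. If $x_\tau\geqslant y+K$, it follows because $r-K\log r$ is
increasing for $r\geqslant K$. Since $y\leqslant Cs^{q/p}$, we conclude
that
\[ \cL(\tilde u)\geqslant c\,s^\delta-C\log s .\]
This is positive for $s\geqslant s_0$, which completes the proof of
\eqref{eq:sub}.

\smallskip\noindent\emph{Proof of (3).} The function $\psi-u$ extends
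continuously to $X\times[s_0,T]$. If it had a negative minimum, this would
be attained at a point $(z,s)$ with $s<T$. The smooth function
$\psi-\tilde u$ would then have a local minimum at $(z,s)$, among times
$s'\geqslant s$. At that point $\dot\psi\geqslant\dot{\tilde u}$ and
$\ddb(\psi-\tilde u)\geqslant0$. This gives
$0=\cL(\psi)\geqslant\cL(\tilde u)>0$, which is a contradiction.
\end{proof}

With the barrier in hand we construct the flow.
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $T>1$ consider the $(\alpha+T\theta)$-plurisubharmonic functions on
$X$ which are at most $\Psi-Tx$ on $U$. Since $\Psi-Tx\to+\infty$ along
$D$, this family contains a constant. It is uniformly bounded above on a
fixed ball, and hence on $X$. The upper semicontinuous regularization
$E_T$ of its supremum is therefore its largest element.

By \cite{BlK}, $E_T$ is a decreasing limit of smooth
$(\alpha+T\theta)$-plurisubharmonic functions. The sets on which these
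functions are at least $\Psi-Tx+1/(2T)$ are compact and decrease to the
empty set, so they are eventually empty. Multiplying one of the functions
by a constant slightly less than one, and adding a small constant, we
obtain a smooth K\"ahler potential $\phi^T_T$ with
\[ E_T\leqslant\phi^T_T\leqslant\Psi-Tx+1/T .\]
Let $\phi^T_s$, for $0<s\leqslant T$, be the solution of \eqref{eq:phi}
with this value at $s=T$, and let $\psi^T=\phi^T+sx$.

We first show that
\begin{equation}\label{eq:upper}
\psi^T\leqslant\Psi+1/T .
\end{equation}
Let $\eta>0$ and $0<s_1<T$. The function $\psi^T-\Psi-\eta(T-s)$ tends to
$-\infty$ along $D$, so it attains its maximum on $U\times[s_1,T]$. At a
maximum point with $s<T$ we would have $\dot\psi^T\leqslant-\eta$ and
$\alpha+\ddb\psi^T\leqslant\omega$, and so $\cL(\psi^T)\leqslant-\eta$.
Hence the maximum is attained at $s=T$. Letting $\eta\to0$ gives
\eqref{eq:upper}.

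Next let $u$ be given by Lemma~\ref{lem:barrier}, for any choice of $m_0$
and $j$. By parts (1) and (2) of the lemma, $u_T-Tx\leqslant E_T$. So by
part (3), for $s_0\leqslant s\leqslant T$ we have
\begin{equation}\label{eq:lower}
\phi^T_s\geqslant-Cs^q\ \text{ on }X,\qquad
\psi^T_s\geqslant\Psi-Cs^{-j}\ \text{ on }\{\Psi\leqslant s^{m_0}\}.
\end{equation}
The constants do not depend on $T$. By \eqref{eq:upper}, the
$(\alpha+s\theta)$-plurisubharmonic function $\phi^T_s$ is uniformly
bounded above on a fixed ball in $U$. This implies that
$\sup_X\phi^T_s\leqslant Cs$ for $s\geqslant1$.

Thus for each large $S$ the functions $\phi^T_S$ are bounded independently
of $T$. By (a), along a sequence $T\to\infty$ the solutions $\phi^T$
converge smoothly on compact subsets of $X\times(0,\infty)$. The equation
bounds their volume forms from below, so the limit $\phi$ is a family of
K\"ahler potentials which solves \eqref{eq:phi}. It satisfies
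$\psi\leqslant\Psi$. The $\phi^T$ were chosen independently of $m_0$ and
$j$, so $\phi$ satisfies \eqref{eq:lower} for all $m_0$ and $j$. This
proves (1).

Let $\phi'$ be any other solution on $X\times(0,\infty)$ with
$\phi'+sx\leqslant\Psi$. Then $\phi'_T\leqslant E_T\leqslant\phi^T_T$. The
maximum principle gives $\phi'\leqslant\phi^T$ for $s\leqslant T$, and so
$\phi'\leqslant\phi$. Thus $\phi$ is the largest such solution.

We now prove (2). The scalar curvature $R$ of an ancient flow on a compact
manifold is nonnegative, and differentiating \eqref{eq:phi} gives
$\ddot\psi=-R$. So $\psi$ is concave in $s$, and
\[ \psi_{s+1}-\psi_s\leqslant\dot\psi_s\leqslant\psi_s-\psi_{s-1}. \]
By (1) it follows that $\dot\psi\to0$ locally uniformly on $U$. In the
variable $t=-s$, the function $w=\psi-\Psi$ satisfies
\begin{equation}\label{eq:w}
\frac{\partial w}{\partial t}=\log\frac{(\omega+\ddb w)^n}{\omega^n}.
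\end{equation}
On a given coordinate ball the right side is greater than $-1$ for large
$s$. So we may replace it by its maximum with $-1$, and extend it by $-1$
to those Hessians for which $\omega+\ddb w$ is not positive. The resulting
operator satisfies the hypotheses of (c). Hence $w\to0$ in $C^{2,1/2}$ on
parabolic cylinders of a fixed size, and the Schauder estimates give
uniform bounds for all higher derivatives. We can then regard
\eqref{eq:w} as a homogeneous linear equation for $w$, which is uniformly
parabolic and whose coefficients have bounded derivatives. So each $C^k$
norm of $w$ is at most a multiple of $\sup|w|$ on a larger cylinder, and
(2) follows from (1).

The upper bound in (3) has already been shown. For the lower bound, take a
point where $x=(s/2A)^{1/(p-1)}$. At this point
\[ \phi_s\leqslant Ax^p-sx=-\tfrac12sx=-c\,s^q .\]
On the other hand $\phi_s\geqslant-Cs$ at any fixed point of $U$, by (1).
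\end{proof}

\begin{cor}\label{cor:collapsed}
The flow of Theorem~\ref{thm:main} is collapsed, in the sense that
Perelman's entropy $\nu(\omega(t))$ tends to $-\infty$ as $t\to-\infty$. In
particular it is not a shrinking soliton. If $\omega$ is not flat, then
$|t|\sup_X|\mathrm{Rm}|\to\infty$.
\end{cor}
\begin{proof}
Fix $z\in U$. By Lemma~\ref{lem:gradient} the function $\sqrt\Psi$ is
Lipschitz. So for $r\geqslant1$ the ball $B_\omega(z,2r)$ lies in
$\{x<Cr^{2/p}\}$, and by \eqref{eq:volume} its volume is at most
$Cr^{2n/q}$. This ball is relatively compact in $U$. Hence for $t$
sufficiently negative it contains $B_{\omega(t)}(z,r)$, and on it
$R\leqslant r^{-2}$. Perelman's noncollapsing theorem, in the form which
assumes only a scalar curvature bound (see \cite{ST}), gives
\[ \limsup_{t\to-\infty}e^{\nu(\omega(t))}\leqslant Cr^{2n/q-2n}. \]
Since $q>1$, the first claim follows by letting $r\to\infty$. The last
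claim follows from the smooth convergence to $\omega$.
\end{proof}

\section{The case of Fano manifolds}\label{sec:fano}
In this section $\theta>0$ and $\alpha=0$. To apply
Theorem~\ref{thm:main} to a complete Calabi-Yau metric we then only have to
check the growth of its potential.

\begin{theorem}\label{thm:fano}
Let $X$ be a Fano manifold with $n\geqslant2$ and let $D\in|-K_X|$.
Suppose that either $D$ is smooth, or $n\geqslant3$ and $D$ is the sum of
two smooth transverse divisors which are linearly equivalent to positive
multiples of one ample divisor. Then $X$ carries a collapsed ancient
K\"ahler-Ricci flow $\omega(t)\in2\pi|t|c_1(X)$ such that
$|t|^{-1}\omega(t)\to2\pi[D]$ as $t\to-\infty$.
\end{theorem}
\begin{proof}
When $D$ is smooth, Tian and Yau \cite{TY} (see also \cite{HSVZ}) construct
a complete metric $\ddb\Psi$ on $U$ with volume form $\Omega$. Its
potential is asymptotic to a positive multiple of $x^{(n+1)/n}$.

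When $D=D_1+D_2$, write $x=x_1+x_2$, where $x_i=-\log|\sigma_i|^2$ and
$\sigma_i$ defines $D_i$. Collins and Li \cite{CL} construct a complete
metric $\ddb\Psi$ on $U$ with volume form $\Omega$. Up to terms of lower
order, $\Psi$ is a function of $(x_1,x_2)$ which is homogeneous of degree
$(n+2)/n$, and which is continuous and positive on the closed quadrant
minus the origin.

After adding a constant to $\Psi$, we therefore have \eqref{eq:hyp} with
$p=(n+1)/n$ in the first case and $p=(n+2)/n$ in the second. So
Theorem~\ref{thm:main} and Corollary~\ref{cor:collapsed} apply. Since
$\psi_s\to\Psi$, the $\theta$-plurisubharmonic functions $s^{-1}\phi_s$
converge to $-x$ locally uniformly on $U$. By compactness they also
converge in $L^1(X)$. The Poincar\'e-Lelong formula then gives
$s^{-1}\omega_s\to\theta+\ddb\log|\sigma|^2=2\pi[D]$ as currents.
\end{proof}

The flow determines $D$. So an isomorphism between two of these K\"ahler
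flows identifies the corresponding pairs $(X,D)$. For example, smooth plane
cubics with different $j$-invariants give non-isomorphic ancient flows on
$\mathbf{P}^2$, and each of these flows has a finite automorphism group.

Setting $t=-e^{-t'}$, the metrics $|t|^{-1}\omega(t)$ solve the normalized
flow of \cite{MS} for all $t'\in\mathbf{R}$. By
Theorem~\ref{thm:main}(3), as $t'\to-\infty$ the oscillation of their
potentials is comparable to $e^{n|t'|}$ when $D$ is smooth, and to
$e^{n|t'|/2}$ when $D$ has two components. If $X$ admits a
K\"ahler-Einstein metric, then the flow converges to one as $t'\to+\infty$,
up to automorphisms \cite{TZhu}. This applies to the smooth hypersurfaces
of degree $n+1$ discussed in \cite{MS}, which are K\"ahler-Einstein by
Fujita~\cite{Fuj}. On such a hypersurface, every smooth hyperplane section
gives a flow line running from a Tian-Yau metric to the K\"ahler-Einstein
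metric.

\section{The case when $-K_X$ is semipositive}\label{sec:nef}
We now take $\alpha$ to be a K\"ahler form. In both of the following
examples $p=2$.

\begin{theorem}\label{thm:nef}
Each of the following metrics is the backward limit of an ancient
K\"ahler-Ricci flow on $X$.
\begin{enumerate}
\item The asymptotically cylindrical Calabi-Yau metrics of \cite{HHN} on
$X\setminus D$, where $X\to\mathbf{P}^1$ is a fibration and $D\in|-K_X|$ is
a smooth fibre.
\item Any invariant flat K\"ahler metric on the open orbit
$(\mathbf{C}^*)^n$ of a projective toric manifold $X$ with $-K_X$ nef.
\end{enumerate}
\end{theorem}
\begin{proof}
In the first case let $\theta$ be the pullback of the Fubini-Study form.
Let $z$ be a coordinate on $\mathbf{P}^1$ with $D=\{z=0\}$. For any K\"ahler
form $\alpha$, the construction of Haskins, Hein and Nordstr\"om
\cite[Theorem D]{HHN} gives a complete metric $\omega=\alpha+\ddb\Psi$ with
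$\omega^n=\Omega$. Its potential satisfies $\Psi=\lambda x^2+O(x)$ for some
$\lambda>0$. Near $D$ the metric is asymptotic to the product of a Ricci
flat metric on $D$ with a multiple of $|z|^{-2}i\,dz\wedge d\bar z$. Hence
$\alpha\leqslant A\omega$, and \eqref{eq:hyp} holds after adding a constant
to $\Psi$.

In the second case let $D$ be the toric boundary, and write
$\zeta_l=\log|z_l|^2$ on $U=(\mathbf{C}^*)^n$. A nef line bundle on a toric
manifold is globally generated. So $K_X^{-1}$ has a metric with
$\theta\geqslant0$ for which
\[ x=\log\sum_{\mu\in P\cap\mathbf{Z}^n}e^{\langle\mu,\zeta\rangle}
+\text{const}, \]
where $P$ is the anticanonical polytope. The origin is an interior point of
$P$, so $x$ is comparable to $1+|\zeta|$. An invariant flat K\"ahler metric
has the form $\omega=\ddb Q(\zeta)$, where $Q$ is a positive definite
quadratic form. Here invariance is under the translations of
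$(\mathbf{C}^*)^n$, and we assume, as is usual in toric geometry, that the
orbits of the compact torus are Lagrangian. This metric is complete, and
$\omega^n=\Omega$ after scaling $\sigma$. Let $\alpha$ be a torus invariant
K\"ahler form on $X$. On $U$ we have $\alpha=\ddb g(\zeta)$, where $g$ has
bounded gradient and bounded Hessian. Thus $\alpha\leqslant A\omega$, and
$\Psi=Q-g+C$ is comparable to $x^2$ when $C$ is large.

In both cases the result follows from Theorem~\ref{thm:main}.
\end{proof}

For $n=2$ the first case includes rational elliptic surfaces. The backward
limits are then gravitational instantons of type ALH, see \cite{Hein}. For
$n=1$ the second case recovers the King-Rosenau solution, by \cite{DHS}.

\begin{thebibliography}{99}
\bibitem{BKN} I. Bakas, S. Kong, L. Ni, Ancient solutions of Ricci flow on
spheres and generalized Hopf fibrations, \emph{J. Reine Angew. Math.} 663
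(2012).
\bibitem{Bam} R. Bamler, Convergence of Ricci flows with bounded scalar
curvature, \emph{Ann. of Math.} 188 (2018).
\bibitem{BG} O. Biquard, H. Guenancia, Degenerating K\"ahler-Einstein
cones, locally symmetric cusps, and the Tian-Yau metric, \emph{Invent.
Math.} 230 (2022).
\bibitem{BlK} Z. B\l ocki, S. Ko\l odziej, On regularization of
plurisubharmonic functions on manifolds, \emph{Proc. Amer. Math. Soc.} 135
(2007).
\bibitem{BLT} T. Bourni, M. Langford, G. Tinaglia, Ancient mean curvature
flows out of polytopes, \emph{Geom. Topol.} 26 (2022).
\bibitem{BK} S. Brendle, N. Kapouleas, Gluing Eguchi-Hanson metrics and a
question of Page, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{CSW} X. Chen, S. Sun, B. Wang, K\"ahler-Ricci flow,
K\"ahler-Einstein metric, and K-stability, \emph{Geom. Topol.} 22 (2018).
\bibitem{CW} X. Chen, B. Wang, Space of Ricci flows (II), Part B,
\emph{J. Differential Geom.} 116 (2020).
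\bibitem{CL} T. Collins, Y. Li, Complete Calabi-Yau metrics in the
complement of two divisors, arXiv:2203.10656.
\bibitem{DHS} P. Daskalopoulos, R. Hamilton, N. Sesum, Classification of
ancient compact solutions to the Ricci flow on surfaces,
\emph{J. Differential Geom.} 91 (2012).
\bibitem{DO} A. Deruelle, T. Ozuch, Orbifold singularity formation along
ancient and immortal Ricci flows, preprint (2024).
\bibitem{Fat} V. A. Fateev, The sigma model (dual) representation for a
two-parameter family of integrable quantum field theories, \emph{Nuclear
Phys. B} 473 (1996).
\bibitem{Fuj} K. Fujita, K-stability of Fano manifolds with not small alpha
invariants, \emph{J. Inst. Math. Jussieu} 18 (2019).
\bibitem{GZ} V. Guedj, A. Zeriahi, Regularizing properties of the twisted
K\"ahler-Ricci flow, \emph{J. Reine Angew. Math.} 729 (2017).
\bibitem{HHN} M. Haskins, H.-J. Hein, J. Nordstr\"om, Asymptotically
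cylindrical Calabi-Yau manifolds, \emph{J. Differential Geom.} 101 (2015).
\bibitem{Hein} H.-J. Hein, Gravitational instantons from rational elliptic
surfaces, \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang, Nilpotent
structures and collapsing Ricci-flat metrics on the K3 surface,
\emph{J. Amer. Math. Soc.} 35 (2022).
\bibitem{King} J. R. King, Exact polynomial solutions to some nonlinear
diffusion equations, \emph{Phys. D} 64 (1993).
\bibitem{Kol} S. Ko\l odziej, The complex Monge-Amp\`ere equation,
\emph{Acta Math.} 180 (1998).
\bibitem{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger
operator, \emph{Acta Math.} 156 (1986).
\bibitem{LW} P. Lu, Y. K. Wang, Ancient solutions of the Ricci flow on
bundles, \emph{Adv. Math.} 318 (2017).
\bibitem{MS} O. Munteanu, G. Sz\'ekelyhidi, On convergence of the
K\"ahler-Ricci flow, \emph{Comm. Anal. Geom.} 19 (2011).
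\bibitem{Ros} P. Rosenau, Fast and superfast diffusion processes,
\emph{Phys. Rev. Lett.} 74 (1995).
\bibitem{Sav} O. Savin, Small perturbation solutions for elliptic
equations, \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem{ST} N. Sesum, G. Tian, Bounding scalar curvature and diameter
along the K\"ahler Ricci flow (after Perelman), \emph{J. Inst. Math.
Jussieu} 7 (2008).
\bibitem{SoT} J. Song, G. Tian, The K\"ahler-Ricci flow through
singularities, \emph{Invent. Math.} 207 (2017).
\bibitem{Tak} R. Takahashi, An ancient solution of the Ricci flow in
dimension 4 converging to the Euclidean Schwarzschild metric, \emph{Comm.
Anal. Geom.} 22 (2014).
\bibitem{TY} G. Tian, S.-T. Yau, Complete K\"ahler manifolds with zero
Ricci curvature I, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem{TZ} G. Tian, Z. Zhang, On the K\"ahler-Ricci flow on projective
manifolds of general type, \emph{Chinese Ann. Math. Ser. B} 27 (2006).
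\bibitem{TZhu} G. Tian, X. Zhu, Convergence of K\"ahler-Ricci flow,
\emph{J. Amer. Math. Soc.} 20 (2007).
\bibitem{Wang} Y. Wang, Small perturbation solutions for parabolic
equations, \emph{Indiana Univ. Math. J.} 62 (2013).
\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge-Amp\`ere equation I, \emph{Comm. Pure Appl.
Math.} 31 (1978).
\end{thebibliography}

\end{document}
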